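# The Fourier coefficients of the quartic and sextic theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Patterson's conjecture on the squares of the Fourier coefficients of the quartic theta function, over every number field containing $i$. Over $\mathbb Q(i)$ we compute all constants. We also prove the conjecture of Chinta, Friedberg and Hoffstein on the coefficients of the sextic theta function at squares, and we express the other sextic coefficients through cubic theta functions of quadratic extensions.

## 1. Introduction

The Whittaker coefficients of Eisenstein series on the $n$-fold cover of $SL_2$ are Kubota's Dirichlet series of $n$-th order Gauss sums [Ku]. They are the rank one case of the series studied by Brubaker and Friedberg [BF]. Their normalized residues $\tau_n(m)$ are the Fourier coefficients of the theta function of order $n$. Patterson [P1] determined $\tau_3$. For $n\ge4$, the periodicity and Hecke relations of Kazhdan and Patterson [KP] leave $\tau_n(\pi)$ undetermined for primes $\pi$.

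There are two conjectures. Ignore the primes dividing $n$, normalize $\tau_n(1)=1$, and let $\tilde g_n$ be the normalized Gauss sum. Patterson [P3] conjectured that
$$\tau_4(m)^2=\sum_{d_1d_2=m}\overline{\tilde g_4(d_1)\tilde g_4(d_2)}\qquad(m\text{ squarefree}).\tag{P}$$
Chinta, Friedberg and Hoffstein [CFH] conjectured, up to the convention for the cubic symbol, that
$$\tau_6(m^2)=\sum_{d_1d_2=m}\overline{\tilde g_3(d_1)\tilde g_3(d_2)}\qquad(m\text{ cubefree}).\tag{CFH}$$

**Previous results.**

- Both conjectures were proved over rational function fields [Ho, CFH]. Over number fields they were tested numerically and refined in [EP, BH].
- Suzuki [Su] evaluated $\tau_4$ at squares and cubes. He also obtained results on the arguments of the coefficients, but not on their moduli (see [FG, §1]).
- Friedberg and Ginzburg [FG] constructed automorphic functions satisfying the predicted relations at a positive density of primes. They could not identify these with the theta functions.
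- De Faveri, Dunn and Hoffstein [FDH] recently proved a mean square lower bound for $\tau_4$ of the expected order. They call the determination of $\tau_4$ a central open problem.

We prove both conjectures. Here is the result over $\mathbb Q(i)$. Put $\lambda=1+i$, and call $c\in\mathbb Z[i]$ primary if $c\equiv1 \bmod\lambda^3$. For primary $c$, let $\epsilon(c)=0$ if $c\equiv1\bmod4$, and $\epsilon(c)=1$ otherwise. Put
$$g(m,c)=\sum_{d\bmod c}\Big(\frac dc\Big)_4e^{2\pi i\operatorname{Im}(md/c)},\qquad \tilde g(c)=\frac{g(1,c)}{\mathrm N(c)^{1/2}},$$
$$\tau^{(j)}(m)=\mathrm N(m)^{1/8}\operatorname*{Res}_{s=5/4}\sum_{c\text{ primary},\ \epsilon(c)=j}\frac{g(m,c)}{\mathrm N(c)^s}\qquad(j=0,1).$$
Our index $m$ corresponds to the index $m/\lambda^2$ of [DDHL].

**Theorem 1.** *Let $m$ be primary and squarefree. If $m\not\equiv1\bmod4$, then $\tau^{(0)}(m)=\tau^{(1)}(m)=0$. If $m\equiv1\bmod4$, then*
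$$\big(\tau^{(0)}(m),\tau^{(1)}(m)\big)=\frac{\pi\,\Gamma(1/4)}{24\,(2\pi)^{1/4}\,\zeta_{\mathbb Q(i)}(2)}\;t(m)\cdot\begin{cases}(\cos\frac\pi8,\ \sin\frac\pi8),&\operatorname{Im}m\equiv0\bmod8,\\ (-\sin\frac\pi8,\ \cos\frac\pi8),&\operatorname{Im}m\equiv4\bmod8,\end{cases}$$
*where*
$$t(m)^2=\sum_{d_1d_2=m,\ d_1,d_2\text{ primary}}\overline{\tilde g(d_1)\tilde g(d_2)}.$$
*In particular $t(m)^2=2\overline{\tilde g(m)}$ for every prime $m\equiv1\bmod 4$.*

Theorem 2 is (P) over an arbitrary number field containing $i$. It gives $\tau_4(m)\ll \mathrm N(m)^\varepsilon$ for squarefree $m$, whereas convexity gives the exponent $1/4+\varepsilon$. Theorem 3 contains (CFH) and treats non-square indices as well.

We do not determine the sign of $t(m)$, which (P) does not predict. We have not compared our constants with the normalizations in [EP] and [BH].

**Method.** A product of theta functions of orders $(4,4,2)$ or $(3,3,3)$ descends to $SL_2$, and its integral diverges logarithmically. If one factor is replaced by an Eisenstein series, Zagier's regularized integral [Za] has a double pole, whose leading coefficient involves only constant terms. On the other hand, unfolding and the Hecke relations turn the integral into a zeta function times a Kubota series. So the same leading coefficient contains the unknown residue. This gives $|\tau_4|^2$ and $\tau_6$. Interchanging the two quartic factors gives the argument of $\tau_4^2$.

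Double poles of related convolutions were part of the original evidence for the conjectures, and Suzuki had proposed a Rankin–Selberg approach to (P). Lemma 4 and formula (7.2) below are known in substance [KP, P2]. We prove them in order to fix the constants.

## 2. Notation and general results

Let $n\ge3$, and let $F$ be a number field containing $\mu_n$, which we embed in $\mathbb C$. Let $\psi=\prod\psi_v$ be a nontrivial character of $\mathbb A/F$. Let $S$ be a finite set of places containing the infinite places, those dividing $n$, and those where $\psi_v$ is ramified. We assume that the ring $\mathcal O$ of $S$-integers is principal.

On $F_S=\prod_{v\in S}F_v$ we use $|x|=\prod_{v\in S}|x|_v$, the character $e=\prod_{v\in S}\psi_v$, the self-dual measure $dx$, and $d^\times x=dx/|x|$. We write $\hat\varphi(\xi)=\int\varphi(t)e(-\xi t)\,dt$. Let $\zeta_S$ be the zeta function of $\mathcal O$, and put
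$$\mathfrak r=\operatorname*{Res}_{s=1}\zeta_S(s),\qquad \nu=\mathfrak r/\zeta_S(2),\qquad \kappa=\nu/n,\qquad s_0=1/n.$$
If $F_S^1$ is the group where $|x|=1$, then $F_S^1/\mathcal O^\times$ has volume $\mathfrak r$.

Normalize the Hilbert symbols of order $n$ by $(u,\pi)_\pi=(\frac u\pi)$ for units $u$, and put $(a,b)=\prod_{v\in S}(a,b)_v$. The group $\Omega=\mathcal O^\times F_S^{\times n}$ is its own annihilator and has index $n^{|S|}$ ([BF, §3], [BH, §2]). Put $g(r,c)=\sum_{d\bmod c}(\frac dc)e(rd/c)$ and $\tilde g(c)=|c|^{-1/2}g(1,c)$. Reciprocity gives $(\frac uc)=(c,u)$ for $u\in\mathcal O^\times$, and
$$g(r,kc)=(k,c)\,g(r,k)\,g(rk^{n-2},c)\qquad(k,c\text{ coprime}).\tag{2.1}$$

Let $\mathcal M$ be the space of functions $\Psi$ on $F_S^\times$ with $\Psi(uc)=(u,c)\Psi(c)$ for all $u\in\Omega$. It has the inner product $\langle\Psi_1,\Psi_2\rangle=\operatorname{avg}\Psi_1\overline{\Psi_2}$, where $\operatorname{avg}$ is the mean over $F_S^\times/F_S^{\times n}$. For $0\ne r\in\mathcal O$ put
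$$D(s,r,\Psi)=\sum_{0\neq c\in\mathcal O/\mathcal O^\times}\frac{g(r,c)\Psi(c)}{|c|^{1+s}},\qquad\rho(r,\Psi)=\operatorname*{Res}_{s=s_0}D(s,r,\Psi),\qquad\tau(r,\Psi)=|r|^{1/(2n)}\rho(r,\Psi).$$
If $b\in\mathcal O^\times$, then $\rho(r,(b,\cdot)\Psi)=\rho(br,\Psi)$.

For $a\in F_S^\times$ define a unitary operator on $\mathcal M$ by $(\sigma(a)\Psi)(ac)=(c,a)\Psi(c)$. Then $\sigma(a)\sigma(b)=(b,a)\sigma(ab)$. Put
$$A(\xi)=\int_{F_S}|v|^{s_0-1}\sigma(v)\,e(-\xi v)\,dv\qquad(\xi\in F_S^\times).$$
Such integrals are Fourier transforms of distributions. They are finite linear combinations of products of Tate gamma factors, and at a finite place they may be computed over any sufficiently large ball. We have $A(\xi a^n)=|a|^{-1}A(\xi)$.

For even $n$, let $\gamma_v(a)$ be the Weil index of $z\mapsto\psi_v(az^2)$ [We], and put $\gamma=\prod_{v\in S}\gamma_v$. Then $\gamma$ is trivial on $\mathcal O^\times F_S^{\times2}$, and $\gamma(ab)=\gamma(a)\gamma(b)(a,b)^{n/2}$. If $\pi$ is a prime of $\mathcal O$ and $\pi\,\|\,m$, then $\gamma_\pi(m)=|\pi|^{-1/2}\sum_{z\bmod\pi}\psi_\pi(mz^2/\pi^2)$.

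### The quartic case

Let $n=4$, so that every $\gamma_v(a)$ is $\pm1$. The space $\mathcal M$ is the sum of the eigenspaces
$$\mathcal M^\eta=\{\Psi:\sigma(l^2)\Psi=\eta(l)\Psi\text{ for all }l\},\qquad\eta=(b,\cdot)^2,\quad b\in\mathcal O^\times.$$
Put $\mathcal V=\mathcal M^1$. Then $\mathcal M^\eta=(b,\cdot)\mathcal V$, so it suffices to know the residues on $\mathcal V$. By Lemma 4 it also suffices to treat squarefree indices $m$. For these put
$$\Delta(m)=\prod_{\pi\mid m}\big(1+\gamma_\pi(m)\big)=\sum_{d_1d_2=m}\gamma(d_1)\Big(\frac{d_2}{d_1}\Big)^2.$$
In such sums $d_1$ runs modulo units.

**Theorem 2.** *Let $n=4$, and let $m\in\mathcal O$ be squarefree.*

(a) *For $\Psi_1,\Psi_2\in\mathcal V$,*
$$\rho(m,\Psi_1)\overline{\rho(m,\Psi_2)}=2\kappa^2\Delta(m)\,\langle A(m)\Psi_1,\Psi_2\rangle.$$

(b) *The form $\rho(m,\cdot)$ is nonzero on $\mathcal V$ if and only if $\gamma_v(m)=1$ at every place $v$ of $F$.*

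(c) *Normalize $\psi$ so that $\gamma_v(1)=1$ for all $v$. There are linear forms $\ell_{[m]}$ on $\mathcal V$, depending only on the class $[m]$ in the finite group $F_S^\times/F_S^{\times4}$, such that*
$$\tau(m,\Psi)^2=\ell_{[m]}(\Psi)^2\;\overline{\tilde g(m)}\,\Delta(m).$$
*One may take $\ell_{[1]}=\tau(1,\cdot)\ne0$.*

The normalization in (c) is always possible. Dirichlet's theorem gives a prime element $r$ with $\gamma_v(r)=1$ for all $v\in S$, and hence for all $v$ by the product formula. Replace $\psi(x)$ by $\psi(rx)$ and add $r$ to $S$.

### The sextic case

Let $F$ and $S$ be as above for $n=6$. Here and in §7, a subscript 6 marks sextic objects. All other notation refers to $n=3$, with $(a,b)=(a,b)_6^2$. Define $p(r,\cdot)\in\overline{\mathcal M}$ by
$$\rho(r,\Psi)=\nu\operatorname{avg}_c\,p(r,c)\Psi(c)\qquad(\Psi\in\mathcal M).$$
These are the cubic theta coefficients. By Lemma 4,
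$$p(d,c)=\overline{\tilde g(d)}\,|d|^{-1/6}(c,d)\,p(1,dc)\qquad(d\text{ cubefree}).$$
For $\Xi\in\overline{\mathcal M}$ put $\Xi^\sharp(c)=\overline{\gamma(c)}\,(c,2)\,\Xi(c)$. Then $\Xi^\sharp\in\mathcal M_6$. As in the quartic case, the twists $(b,\cdot)_6\,\Xi^\sharp$ with $b\in\mathcal O^\times$ span $\mathcal M_6$.

**Theorem 3.** *Let $\Xi\in\overline{\mathcal M}$.*

(a) *For every cubefree $m\in\mathcal O$,*
$$\rho_6(m^2,\Xi^\sharp)=\frac\nu2\sum_{d_1d_2=m}\operatorname{avg}_c\ p(d_1,c)\,p(d_2,c)\,\Xi(c).$$
*For $m=1$ this is nonzero for some $\Xi$.*

(b) *Let $b\in\mathcal O^\times$ be a non-square such that $\mathcal O[\sqrt b]$ is principal. Define $p_K$ for $K=F(\sqrt b)$, the character $\psi\circ\operatorname{Tr}$, and the places above $S$. Then*
$$\rho_6(b,\Xi^\sharp)=\frac\nu2\operatorname{avg}_{c\in F_S^\times}\ p_K(1/\sqrt b,c)\,\Xi(c).$$

Suppose $m$ is a cubefree product of primes lying in $F_S^{\times3}$, and take for $d_1,d_2$ its subproducts. Then (a) reads
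$$\tau_6(m^2,\Xi^\sharp)=\tau_6(1,\Xi^\sharp)\sum_{d_1d_2=m}\overline{\tilde g(d_1)\tilde g(d_2)},$$
which is (CFH). For general $m$, part (a) supplies the factors at $S$.

The hypotheses of (b) can be met for any non-square $b$ by enlarging $S$; see (3.7). Formula (7.2) determines $p_K(1/\sqrt b,\cdot)$ up to a scalar of modulus one. Thus $|\rho_6(b,\Xi^\sharp)|$ is given by a finite expression for every $b$.

## 3. Theta functions

### Eisenstein series

Let $\widetilde G$ be the $n$-fold cover of $SL_2(\mathbb A)$. Let $x(t)$ and $y(t)$ be the canonical lifts of the upper and lower unipotent matrices. At each place put $w(a)=x(a)y(-1/a)x(a)$, $w=w(-1)$ and $h(a)=w(a)w$. We normalize the cover by $h(a)h(b)=(b,a)_v\,h(ab)$. Steinberg's relations give
$$\begin{gathered}wh(a)=h(a^{-1})w,\qquad h(a)x(t)=x(a^2t)h(a),\qquad y(t)w=wx(-t),\\ wx(t)=x(-1/t)\,h(1/t)\,y(1/t).\end{gathered}\tag{3.1}$$
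The cover splits over $SL_2(F)$, over $SL_2(F_v)$ for $v\mid\infty$, and over $SL_2(\mathcal O_v)$ for $v\notin S$. These lifts are generated by the elements $x(t)$ and $y(t)$.

Let $\mathbf K$ be the standard maximal compact subgroup, and put $H(x(t)h(a)k)=|a|_{\mathbb A}$. Unless stated otherwise, functions on $\widetilde G$ are smooth, and right invariant under $\mathbf K_v$ for $v\notin S$ and for $v\mid\infty$.

Let $I(s)$ be the space of genuine functions $f$ that are left invariant under $x(\mathbb A)$ and $h(F^\times)$ and satisfy $f(h(a^n)g)=|a^n|_{\mathbb A}^{1+s}f(g)$. The formula
$$\mathbf f(g)(c)=|c|^{1+s}f(h(c)^{-1}g)\qquad(g\in\widetilde G_S,\ c\in F_S^\times)$$
identifies $I(s)$ with the genuine functions $\mathbf f:\widetilde G_S\to\mathcal M$ such that $\mathbf f(x(t)h(a)g)=|a|^{1+s}\sigma(a)\mathbf f(g)$.

Let $E(f)$ be the Eisenstein series. Write $W_r$ for the Fourier coefficient with respect to $\psi(rt)$, and a subscript $N$ for the constant term. For $g\in\widetilde G_S$, the coefficient $W_rE(f)(g)$ vanishes unless $r\in\mathcal O$, and then
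$$W_rE(f)(g)=\mathbf 1_{r=0}\,f(g)+D\Big(s,r,\int_{F_S}\mathbf f(wx(t)g)\,e(-rt)\,dt\Big).\tag{3.2}$$
Indeed, the big cell contributes $\int_{\mathbb A}f(wx(t)g)\psi(-rt)\,dt$. The integral outside $S$ is a sum over reduced fractions $t=d/c\in F/\mathcal O$. At $v\mid c$ we use (3.1) and $h(c/d)=(d,c)_v\,h(c)h(1/d)$. Invariance under $h(F^\times)$ then turns the term $d/c$ into $(\frac dc)e(rd/c)$ times the $S$-integral of $f(h(c)^{-1}wx(t)g)$.

In particular $E(f)_N=f+Mf$, where
$$Mf(g)=\frac{\zeta_S(ns)}{\zeta_S(ns+1)}\int_{F_S}f(wx(t)g)\,dt.\tag{3.3}$$
The integrals over $F_S$ converge absolutely for $\operatorname{Re}s>0$.

For $f\in I(s_0)$ put $f_s=fH^{s-s_0}$. We use the following standard facts [Ku, MW].

- $E(f_s)$ is meromorphic. Its poles in $\operatorname{Re}s>0$ are simple and are those of $Mf_s$.
- $E-E_N$ decreases rapidly as $H\to\infty$, locally uniformly in $s$ once poles are cleared.
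- Residues are orthogonal to cusp forms, so they are determined by their constant terms.
- $M$ is its own transpose.

The theta function attached to $f$ is $\theta=\operatorname{Res}_{s=s_0}E(f_s)$.

### Test vectors

Let $\varphi=\varphi_f\otimes\varphi_\infty$, where $\varphi_f$ is a Schwartz function at the finite places of $S$ and $\varphi_\infty(t)=\prod_{v\mid\infty}(1+t_v\bar t_v)^{-1-s_0}$. Since $\varphi_\infty$ is a positive superposition of Gaussians, $\hat\varphi_\infty$ is positive. It is also continuous and rapidly decreasing.

For $\Psi\in\mathcal M$ there is $f\in I(s_0)$ with $\mathbf f(wx(t))=\varphi(t)\Psi$. We say that its theta function has *type* $(\Psi,\varphi)$. For $r\ne0$ and $c\in F_S^\times$, formulas (3.1)–(3.3) give
$$W_r\theta(h(c)^{-1})=|c|^{s_0-1}\,\hat\varphi(r/c^2)\,\rho\big(r,\sigma(c^{-1})^{-1}\Psi\big),\tag{3.4}$$
$$\theta_N(wh(c)^{-1}x(t))=\kappa|c|^{1-s_0}U_c(t),\qquad \widehat{U_c}(\xi)=(A(\xi)\Psi)(c)\,\hat\varphi(\xi).\tag{3.5}$$
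For (3.5), use $wx(1/v)w=x(-v)h(v)wx(-v)$. It shows that $U_c(t)=\int|v|^{s_0-1}(\sigma(v)\Psi)(c)\,\varphi(t-v)\,dv$.

Let $\mathbf K(\mathfrak a)$ be a lifted principal congruence subgroup at the finite places of $S$, of sufficiently small level $\mathfrak a$. It is normalized by $w$. Let $f^\Psi\in I(s_0)$ be supported at these places on the Borel subgroup times $\mathbf K(\mathfrak a)$, with $\mathbf f^\Psi=\Psi$ on $\mathbf K(\mathfrak a)$. Call its theta function $\theta^\Psi$. The right translate $w\theta^\Psi$ has type $(\Psi,\mathbf 1_{\mathfrak a}\otimes\varphi_\infty)$. The central element $w^2=h(-1)$ acts trivially.

### Hecke relations

**Lemma 4.** *Let $\pi$ be a prime of $\mathcal O$ and $q=|\pi|$. Let $\rho^\pi$ be the residue of the series $D$ restricted to $\pi\nmid c$. Then $\rho(r,\Psi)=(1+q^{-1})\rho^\pi(r,\Psi)$.*

*Consequently $\rho(rl^n,\Psi)=\rho(r,\Psi)$, and $\rho(r,\Psi)=0$ if $\pi^{n-1}\|\,r$. For $k$ squarefree and prime to $r$,*
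$$\rho(rk^{n-2},\Psi)=\overline{g(r,k)}\,|k|^{s_0-1}\rho(r,\sigma(k)\Psi).\tag{3.6}$$

*Proof.* Let $f\in I(s_0)$. Let $f^\flat$ equal $f$ where the bottom row $(c,d)$ of $g_\pi$ satisfies $|d|_\pi\le|c|_\pi$, and zero elsewhere. It is Iwahori invariant at $\pi$. For $0\neq r\in\mathcal O$, the coefficients of $E(f_s^\flat)$ are given by (3.2) with $\pi\nmid c$.

Fix the components of $g$ away from $\pi$, and put $M_\pi f(g_\pi)=\int_{F_\pi}f(wx(t)g_\pi)\,dt$. By (3.1), the shell $|t|_\pi=q^j$ with $j\ge1$ contributes $(1-q^{-1})q^{-j/n}f(1)$ to $M_\pi f(1)$ if $n\mid j$, and zero otherwise. Hence
$$M_\pi f(1)=M_\pi f(w)=(1+q^{-1})f(1).$$
In $M_\pi f^\flat(1)$ the integral is restricted to $|t|_\pi\le1$, and in $M_\pi f^\flat(w)$ to $|t|_\pi\ge1$. Both equal $f(1)$. Applying this to the left translates of $f$ by $h(F_\pi^\times)$ gives $M_\pi f=(1+q^{-1})M_\pi f^\flat$ everywhere.

So the residues attached to $f$ and $(1+q^{-1})f^\flat$ have the same constant term, and they are equal. Taking type $(\Psi,\varphi)$ with $\hat\varphi(r)\ne0$ proves the first claim. Periodicity follows, since $\rho^\pi(r\pi^n,\Psi)=\rho^\pi(r,\Psi)$.

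If $\pi^{n-1}\|\,r$, only the powers $\pi^0$ and $\pi^n$ occur in $c$, and $g(r,\pi^n)=-q^{n-1}$. Then $\rho=(1-q^{-2})\rho^\pi$, which forces $\rho=0$. If $\pi\nmid r$, then (2.1) gives
$$\rho(r,\Psi)=\rho^\pi(r,\Psi)+g(r,\pi)\,q^{-1-s_0}\rho^\pi(r\pi^{n-2},\sigma(\pi)^{-1}\Psi).$$
With the first claim this is (3.6) for $k=\pi$. The general case follows by induction from (2.1). ∎

### Enlarging $S$

Let $S'$ be obtained from $S$ by adding finitely many primes $\pi$, and mark the corresponding objects with a prime. Put $V=F_S^\times\times\prod_\pi\mathcal O_\pi^\times$. Then $F_{S'}^\times=\mathcal O'^\times V$ and $\mathcal O'^\times\cap V=\mathcal O^\times$. So means of $\mathcal O'^\times$-invariant functions may be computed on $V$.

Each $\Psi\in\mathcal M$ gives a unique $\Psi'\in\mathcal M'$ with $\Psi'(c,u)=\Psi(c)$ on $V$. The series $D'(s,r,\Psi')$ is $D(s,r,\Psi)$ restricted to $c$ prime to the new primes. Since $\nu=\nu'\prod(1+|\pi|^{-1})$, repeated use of Lemma 4 gives
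$$\rho(r,\Psi)/\nu=\rho'(r,\Psi')/\nu'\qquad(0\neq r\in\mathcal O).\tag{3.7}$$

## 4. The double pole

Let $\Phi$ be a function on $SL_2(F)\backslash\widetilde G$ whose complex conjugate is genuine. Suppose that $\overline{\Phi_0}\in I(s_0)$ and that $\Phi-\Phi_0$ decreases rapidly as $H\to\infty$. For $\Psi\in\mathcal M$ put
$$Z(s,\Psi)=\int_{F_S^\times/\mathcal O^\times}(\Phi_N-\Phi_0)(h(c)^{-1})\,\Psi(c)\,|c|^{1-s}\,d^\times c.$$
Write
$$[f_1,f_2]=\int_{\mathbf K}\int_{F_S^1/\mathcal O^\times}(f_1f_2)(h(a)k)\,da\,dk.$$
We use the Haar measure $|a|^{-2}dt\,d^\times a\,dk$. Let $\mathcal F_T$ be $SL_2(F)\backslash SL_2(\mathbb A)$ with the cusp $H>T$ removed.

**Proposition 5.** *The integral $Z(s,\Psi)$ converges for large $\operatorname{Re}s$ and continues meromorphically. Moreover*
$$\lim_{s\to s_0}(s-s_0)^2Z(s,\Psi)=\mathfrak r\kappa\operatorname{avg}_c\Big(\Psi(c)\,|c|^{-1-s_0}\int_{F_S}\Phi_0(wh(c)^{-1}x(t))\,dt\Big).\tag{4.1}$$
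*Suppose that $\mathbf K(\mathfrak a)$ fixes $\Phi$. Then this limit also equals $C_{\mathfrak a}[\Phi_0,\theta^\Psi_N]$, where $C_{\mathfrak a}>0$ depends only on $\mathfrak a$. If $[\Phi_0,Mf_s^\Psi]=0$ for all $s$, then*
$$\operatorname*{Res}_{s=s_0}Z(s,\Psi)=C_{\mathfrak a}\lim_{T\to\infty}\int_{\mathcal F_T}\Phi\,\theta^\Psi.$$

*Proof.* We follow Zagier [Za]. Every $SL_2(F)$-translate of $g$ has height at most $\max(H(g),H(g)^{-1})$. So $\Phi$ grows at most polynomially as $H\to0$. This gives convergence, and justifies the unfolding below, for large $\operatorname{Re}s$.

Put $f=f^\Psi$. Integrals over ranges of $H$ are taken modulo $x(\mathbb A)h(F^\times)$. The support of $f$ gives $Z(s,\Psi)=C_{\mathfrak a}\int_{H>0}(\Phi_N-\Phi_0)f_s$.

For $T>1$, let $\Lambda^TE$ equal $E$ on $\mathcal F_T$ and $E-E_N$ in the cusp. Unfolding gives
$$\int\Phi\,\Lambda^TE(f_s)=\int_{H\le T}\Phi_Nf_s-\int_{H>T}\Phi_NMf_s.$$
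Therefore
$$\begin{aligned}C_{\mathfrak a}^{-1}Z(s,\Psi)={}&\int\Phi\,\Lambda^TE(f_s)+\int_{H>T}(\Phi_N-\Phi_0)(f_s+Mf_s)\\&-\frac{T^{s+s_0}}{s+s_0}[\Phi_0,f_s]+\frac{T^{s_0-s}}{s-s_0}[\Phi_0,Mf_s].\end{aligned}$$
Every term is meromorphic. Only the last can have a double pole at $s_0$, and its leading coefficient is $[\Phi_0,\theta_N^\Psi]$. Transposing $M$, and using (3.3) and the support of $f$, gives (4.1).

If the last term vanishes identically, the residue is $\int\Phi\,\Lambda^T\theta^\Psi+\int_{H>T}(\Phi_N-\Phi_0)\theta_N^\Psi$. Now let $T\to\infty$. ∎

## 5. Proof of Theorem 2

Let $n=4$. Note that $(z,z)=\pm1$. For units $u,b$ and $\beta=(b,\cdot)$, the definitions give
$$\begin{gathered}\sigma(u)\Psi=(u,\cdot)^2\Psi,\qquad\sigma(z)(\beta\Psi)=\beta(z)^{-1}\beta\,\sigma(z)\Psi,\\ \gamma\,\overline{\sigma(z)\Psi}=\gamma(z)\,\sigma(z)(\gamma\overline\Psi),\qquad\sigma(z^{-1})=\eta(z)\sigma(z)\ \text{ on }\mathcal M^\eta.\end{gathered}\tag{5.1}$$

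In the Weil representation [We], $\zeta\in\mu_4$ acts by $\zeta^2$, and
$$\omega(x(t))\phi(z)=e(-tz^2)\phi(z),\qquad\omega(h(a))\phi(z)=\gamma(a)|a|^{1/2}\phi(az),$$
$$\omega(w)\phi(z)=\int\phi(u)e(2uz)\,du.$$
We take $\phi=\phi_f\otimes\phi_\infty$, where $\phi_\infty$ is the positive Gaussian fixed by $\mathbf K_\infty$. The function $\vartheta_\phi(g)=\sum_{k\in\mathcal O}\omega(g)\phi(k)$ on $\widetilde G_S$ extends to an automorphic form with constant term $\omega(g)\phi(0)$.

### Step 1: unfolding

Let $X_j\in\mathcal M^{\eta_j}$ for $j=1,2$, and let $\theta$ have type $(X_1,\varphi)$. Proposition 5 applies to $\Phi=\theta\vartheta_\phi$ and $\Phi_0=\theta_N\vartheta_{\phi,N}$. By (3.4),
$$(\Phi_N-\Phi_0)(h(c)^{-1})=\gamma(c)|c|^{-5/4}\sum_{k\ne0}\rho\big(k^2,\sigma(c^{-1})^{-1}X_1\big)\,\hat\varphi(k^2/c^2)\,\phi(k/c).$$
In $Z(s,X_2)$, unfold the units and put $c=k/z$. We have
$$\sigma(z/k)^{-1}=(z,k)(z,z)\,\sigma(k^{-1})^{-1}\sigma(z^{-1}),\qquad X_2(k/z)=(z,k)(z,z)\,(\sigma(z)X_2)(k),$$
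and $\gamma(k/z)=(z,k)^2\gamma(k)\gamma(z)$. The symbols cancel, so
$$Z(s,X_2)=\int_{F_S^\times}\phi(z)\hat\varphi(z^2)|z|^{s+1/4}\gamma(z)\,Q_s\big(\sigma(z^{-1})X_1,\sigma(z)X_2\big)\,d^\times z,$$
where
$$Q_s(X_1,X_2)=\sum_{0\neq k\in\mathcal O/\mathcal O^\times}|k|^{-s-1/4}\gamma(k)\,\rho\big(k^2,\sigma(k^{-1})^{-1}X_1\big)X_2(k).$$

Write $k=k_0l^2$ with $k_0$ squarefree. Lemma 4 gives $\rho(k^2,X)=\overline{g(1,k_0)}\,|k_0|^{-3/4}\rho(1,\sigma(k_0)X)$. Also
$$\sigma(k_0)\sigma(k^{-1})^{-1}X_1=(k_0,l)^2\eta_1(k_0l)X_1,\qquad X_2(k)=(k_0,l)^2\eta_2(l)X_2(k_0).$$
Since $g(1,c)=0$ unless $c$ is squarefree, we obtain
$$Q_s(X_1,X_2)=L_S(2s+\tfrac12,\eta_1\eta_2)\,\rho(1,X_1)\,\overline{D(\bar s,1,\gamma\eta_1\overline{X_2})}.$$
Here $L_S(s,\eta)=\sum_{0\ne l\in\mathcal O/\mathcal O^\times}\eta(l)|l|^{-s}$. By (5.1), the quotient $Z(s,X_2)/L_S(2s+\frac12,\eta_1\eta_2)$ therefore has at most a simple pole at $s=1/4$, with residue
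$$\int_{F_S}\phi(z)\hat\varphi(z^2)\,k_{12}(z)\,\frac{dz}{|z|^{1/2}},\qquad k_{12}(z)=\rho(1,\sigma(z)X_1)\,\overline{\rho\big(1,\sigma(z)(\gamma\eta_1\overline{X_2})\big)}.\tag{5.2}$$

### Step 2: part (a) for units

Take $X_1=\Psi_1$ and $X_2=\gamma\overline{\Psi_2}$, both in $\mathcal V$. Let $\phi_f$ be the characteristic function of a compact open neighbourhood of $1$ consisting of fourth powers. Put
$$J=\int\phi(z)\hat\varphi(z^2)|z|^{-1/2}dz,$$
and choose $\varphi_f$ so that $J\ne0$. By (5.2), the left side of (4.1) is $\frac12\mathfrak rJ\,\rho(1,\Psi_1)\overline{\rho(1,\Psi_2)}$.

Let $\phi_*$ be the density of the image of $\phi(z)\,dz$ under $z\mapsto z^2$. By (3.5),
$$\Phi_0(wh(c)^{-1}x(t))=\kappa\,\gamma(c)\,|c|^{5/4}\,U_c(t)\,\widehat{\phi_*}(t).$$
This is integrable in $t$. We have $\widehat{U_c}\in L^1\cap L^3$ and $\phi_*\in L^1\cap L^{3/2}$, so their correlation is continuous and integrable. Fourier inversion gives
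$$\int U_c\,\widehat{\phi_*}\,dt=\int\widehat{U_c}(z^2)\phi(z)\,dz=J\,(A(1)\Psi_1)(c).$$
Hence the right side of (4.1) is $\mathfrak r\kappa^2J\langle A(1)\Psi_1,\Psi_2\rangle$. This proves (a) for $m=1$. Replacing $\psi(x)$ by $\psi(mx)$ proves it for all $m\in\mathcal O^\times$.

### Step 3: part (a) in general

Add the primes dividing $m$ to $S$, so that $m$ becomes a unit. The extensions $\Psi_j'$ lie in $\mathcal V'$, because $\sigma(l^2)$ fixes them for $l\in V$ and for $l\in\mathcal O'^\times$. They are also fixed by $\sigma(\mathcal O_\pi^\times)$ for $\pi\mid m$.

Let $v\in F_{S'}^\times$. If some $v_\pi$ has odd valuation, then $\sigma(\mathcal O_\pi^\times)$ acts on $\sigma(v)\Psi_1'$ by the quadratic character, so $\langle\sigma(v)\Psi_1',\Psi_2'\rangle=0$. If $v_\pi=u_\pi\pi^{2j_\pi}$ for all $\pi\mid m$, then
$$\langle\sigma(v)\Psi_1',\Psi_2'\rangle=\langle\sigma(v_S)\Psi_1,\Psi_2\rangle\prod_{\pi\mid m}\Big(\frac{u_\pi}\pi\Big)^{2j_\pi}.$$
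So $\langle A'(m)\Psi_1',\Psi_2'\rangle$ equals $\langle A(m)\Psi_1,\Psi_2\rangle$ times the product over $\pi\mid m$ of
$$\sum_{j\in\mathbb Z}q^{-j/2}\int_{\mathcal O_\pi^\times}\Big(\frac u\pi\Big)^{2j}\psi_\pi(-mu\pi^{2j})\,du,\qquad q=|\pi|.$$
The even $j\ge0$ contribute $1$ in total. The term $j=-1$ contributes $\gamma_\pi(m)$, and the other terms vanish. Now (a) follows from Step 2 and (3.7).

### Step 4: part (b)

By (a), $\rho(m,\cdot)\neq0$ on $\mathcal V$ exactly when $\Delta(m)\operatorname{tr}_{\mathcal V}A(m)\ne0$. If $v$ is not a square, then $\sigma(v)$ anticommutes with some $\sigma(a)$ and has trace zero. If $v$ is a square, it acts trivially on $\mathcal V$. The archimedean factors of $A(m)$ are positive. Hence the trace is a positive multiple of the product, over the finite places $v\in S$, of
$$\alpha_v=\int_{F_v}|z|_v^{-1/2}\psi_v(mz^2)\,dz.$$

For a fractional ideal $L$ of $F_v$ put $I(L)=\operatorname{vol}(L)^{-1/2}\int_L\psi_v(mz^2)\,dz$. This is real because $i\in F_v$. Expanding $|z|_v^{-1/2}$ in characteristic functions of ideals shows that $\alpha_v$ is a positive multiple of $\sum_LI(L)$.

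Let $L^\perp$ be the dual of $L$ for $\psi_v(2mzz')$. The defining property of the Weil index gives $I(L^\perp)=\gamma_v(m)I(L)$. If $L\subseteq L^\perp$, then $\psi_v(mz^2)$ is a character of $L$, so $I(L)\ge0$, with strict inequality for small $L$. Thus $\alpha_v$ is a positive multiple of $1+\gamma_v(m)$. This proves (b).

### Step 5: symmetry

Return to general $X_j\in\mathcal M^{\eta_j}$ and general $\phi_f$. Choose $\mathfrak a$ so small that $\mathbf K(\mathfrak a)$ fixes $\phi$, and that $\widehat{\mathbf 1_{\mathfrak a}}(z^2)=\operatorname{vol}(\mathfrak a)$ on the supports of $\phi$ and $\omega(w)\phi$. Put $\theta_j=\theta^{X_j}$, and apply Step 1 to $\theta=w\theta_1$.

If $\eta_1=\eta_2$, put $P(\theta,\theta',\vartheta)=[\theta_N\vartheta_N,\theta'_N]$, and consider the coefficient of the double pole of $Z$.

If $\eta_1\ne\eta_2$, put $P(\theta,\theta',\vartheta)=\lim_T\int_{\mathcal F_T}\theta\theta'\vartheta$, and consider the residue of $Z$. In this case $[\Phi_0,Mf_s^{X_2}]=0$, because the substitution $a\mapsto l^2a$ multiplies the integrand by $\eta_1\eta_2(l)$. Also $L_S(1,\eta_1\eta_2)\ne0$.

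In both cases, Proposition 5 shows that the coefficient in question equals $C_{\mathfrak a}P(w\theta_1,\theta_2,\vartheta_\phi)$. The form $P$ is symmetric in its first two arguments. It is also invariant under simultaneous right translation by $w\in\mathbf K$. Hence
$$P(w\theta_1,\theta_2,\vartheta_\phi)=P(w\theta_2,\theta_1,\vartheta_{\omega(w)\phi}).$$

Evaluate both sides by (5.2). The functions $k_{12}$ and $k_{21}$ do not depend on $z_\infty$, so the factor $\hat\varphi(z^2)$ multiplies both sides by the same positive constant. Therefore
$$\int\phi\,k_{12}\,|z|^{-1/2}dz=\int(\omega(w)\phi)\,k_{21}\,|z|^{-1/2}dz.$$
Here $\phi_f$ is arbitrary, and $|z_\infty|^{-1/2}$ is its own Fourier transform. It follows that
$$k_{12}(1)=\int_{F_S}k_{21}(z)\,e(2z)\,\frac{dz}{|z|^{1/2}}.\tag{5.3}$$

### Step 6: part (c)

For $\Psi\in\mathcal V$ put $\Psi^*(c)=\gamma(2c)\overline{\Psi(c)}$, which lies in $\mathcal V$. First let $m$ be a unit, and put $\beta=(m,\cdot)$. Take $X_1=\beta\Psi_2$ and $X_2=\beta^2\gamma\overline{\Psi_1}$, so that $\eta_1=\beta^2$ and $\eta_2=1$. By (5.1), $k_{12}(1)=\overline{\rho(1,\Psi_1)}\rho(m,\Psi_2)$ and
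$$k_{21}(z)=\beta(z)\,\rho\big(1,\sigma(z)(\beta^2\gamma\overline{\Psi_1})\big)\,\overline{\rho\big(m,\sigma(z)(\beta^2\gamma\overline{\Psi_2})\big)}.$$
Replace $z$ by $z/(2m)$ in (5.3). The operator $\sigma(z/(2m))$ is a root of unity times $\sigma(z)\circ(2m,\cdot)^2$, and the root of unity cancels between the two factors. For units $m$ we obtain
$$\overline{\rho(1,\Psi_1)}\rho(m,\Psi_2)=\frac{\overline{g(1,m)}}{|m|}\int_{F_S}(m,z)\,\rho(1,\sigma(z)\Psi_1^*)\,\overline{\rho(m,\sigma(z)\Psi_2^*)}\;e(z/m)\,\frac{dz}{|z|^{1/2}},\tag{5.4}$$
the factor in front being $1$.

In fact (5.4) holds for every squarefree $m$. To see this, add the primes of $m$ to $S$ and apply the unit case to $\Psi_1',\Psi_2'$. We have $(\Psi')^*=(\Psi^*)'$. The product of the two residues is invariant under $z\mapsto zu$ for $u\in\mathcal O_\pi^\times$, while $(m,u)_\pi=\overline{(\frac u\pi)}$. So only $z_\pi\in\mathcal O_\pi^\times$ contributes, and the new places give
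$$\prod_{\pi\mid m}\int_{\mathcal O_\pi^\times}\overline{\Big(\frac u\pi\Big)}\psi_\pi(u/m)\,du=\frac{\overline{g(1,m)}}{|m|}.$$
With (3.7), this is (5.4). Replacing $z$ by $mz$ gives
$$\overline{\rho(1,\Psi_1)}\rho(m,\Psi_2)=\overline{\tilde g(m)}\int_{F_S}(m,mz)\,\rho(1,\sigma(mz)\Psi_1^*)\,\overline{\rho(m,\sigma(mz)\Psi_2^*)}\;e(z)\,\frac{dz}{|z|^{1/2}}.\tag{5.5}$$

Now fix a class $[m]$. If $\rho(m,\cdot)$ vanishes on $\mathcal V$ for all squarefree $m$ in the class, put $\ell_{[m]}=0$.

Otherwise, recall that $|m|^{1/4}A(m)$ depends only on the class. By (a) there is one linear form $\ell\neq0$ such that $\tau(m,\cdot)=t(m)\ell$ and $|t(m)|^2=\Delta(m)$ throughout the class. By (b), $\rho(1,\cdot)\ne0$. So (5.5) gives $t(m)=\varepsilon\,\overline{\tilde g(m)}\,\overline{t(m)}$, with $\varepsilon$ depending only on the class. Hence $t(m)^2=\varepsilon\,\overline{\tilde g(m)}\Delta(m)$, and we take $\ell_{[m]}=\sqrt\varepsilon\,\ell$. ∎

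## 6. Proof of Theorem 1

Take $S=\{\infty,\lambda\}$, $\psi_\infty(z)=e^{2\pi i\operatorname{Im}z}$ and $\psi_\lambda(z)=e^{-2\pi i\operatorname{Im}z}$. Then $\mathcal O_\lambda$ has volume $1$, and $\kappa=\pi/(24\zeta_{\mathbb Q(i)}(2))$. For odd $m$, the archimedean factor of $|m|^{1/4}A(m)$ is
$$\frac{\sqrt\pi\,\Gamma(1/4)}{\Gamma(3/4)}=\frac{\Gamma(1/4)^2}{\sqrt{2\pi}}.$$

We have $F_\lambda^\times=\mathcal O^\times\times U$, where $U=1+\lambda^3\mathcal O_\lambda$ has volume $1/8$. Write $a\in U$ as $1+2x+2yi$, with $x,y\in\mathbb Z_2$ and $x\equiv y\equiv\epsilon(a)\bmod 2$. Quartic reciprocity and its supplements say that
$$(a,c)=(-1)^{\epsilon(a)\epsilon(c)}\ \ (c\in U),\qquad(a,i)=i^{-x},\qquad(a,2)=i^{-y}.$$
Also $\gamma(a)=(-1)^{\epsilon(a)}$, since $\sum_{z\bmod2}\psi_\lambda(az^2/4)=2(-1)^y$. By Theorem 2(b), the residues on $\mathcal V$ vanish if $\epsilon(m)=1$.

Let $\epsilon(m)=0$ from now on. In a primary factorization $m=d_1d_2$ we then have $(d_1,d_2)=\gamma(d_1)$. So (2.1) gives
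$$\overline{\tilde g(m)}\,\Delta(m)=\sum_{d_1d_2=m}\overline{\tilde g(d_1)\tilde g(d_2)}.\tag{6.1}$$

**The modulus.** Let $\mathbf e_j\in\mathcal V$ restrict on $U$ to the characteristic function of $\{\epsilon=j\}$. Then $\tau^{(j)}(m)=\tau(m,\mathbf e_j)$ and $\langle\mathbf e_j,\mathbf e_j\rangle=1/2$. On the span of $\mathbf e_0,\mathbf e_1$,
$$\sigma(2^ji^ka)=i^{kx+jy}\,\mathsf Z^{j+k}\mathsf X^{\epsilon(a)},\qquad\mathsf Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\mathsf X=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The operator $\sigma(\lambda)$ is multiplication by $i^{-x-y}$, which has mean zero on each set $\{\epsilon=j\}$. So elements of odd valuation send the span into its orthogonal complement.

Put $v=2^ji^ka/m$ in the definition of $A(m)$. Its $\lambda$-adic factor, compressed to the span, is
$$\mathsf A=\frac18\sum_{j\in\mathbb Z}\sum_{k=0}^32^{-j/2}(m,2^ji^k)\,\mathsf Z^{j+k}\operatorname*{mean}_{a\in U}\Big(i^{kx+jy}\,e^{2\pi i2^j\operatorname{Im}(i^ka)}\,\mathsf X^{\epsilon(a)}\Big).$$
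For odd $k$, the mean over $y$ forces $j$ to be even and the mean over $x$ forces $j=-3$. These terms therefore vanish. Since $(m,-1)=1$, the terms $k=0,2$ combine into the mean of
$$i^{jy}\big(e^{2\pi i2^{j+1}y}+(-1)^ye^{-2\pi i2^{j+1}y}\big)\mathsf X^{\epsilon(a)}.$$
This mean is $1$ for even $j\ge-2$, is $1-\mathsf X$ for $j=-3$, and is $0$ otherwise. Hence
$$\mathsf A=\frac12\left(1+\frac{(m,2)}{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}\right),\qquad(m,2)=(-1)^{\operatorname{Im}(m)/4}.$$
This matrix has rank one, as Theorem 2(a) requires. It is the orthogonal projection onto the unit vector displayed in Theorem 1. So Theorem 2(a) gives the formula of Theorem 1 with $|t(m)|^2=\Delta(m)$. Since $\overline{g(1,c)}=g(1,\bar c)$, the number $t(1)$ is real, and $t(1)=\pm1$.

**The argument.** We have $\gamma(2a)=1$ on $U$, so $\mathbf e_j^*=\mathbf e_j$. Put
$$R(z)=\sum_{j=0}^1(-1)^j\rho(1,\sigma(z)\mathbf e_j)\,\overline{\rho(m,\sigma(z)\mathbf e_j)}.$$
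Then $R(2^ji^kaz)=(-1)^{\epsilon(a)}R(z)$ for $a\in U$. By the formula just proved, $R(1)$ is a nonzero real multiple of $\overline{t(m)}$. Identity (5.5) gives
$$\overline{R(1)}=\overline{\tilde g(m)}\int_{F_S}(m,z)\,R(z)\,e(z)\,|z|^{-1/2}dz.$$

The archimedean factor of this integral is $1$. The character $(-1)^{\epsilon(a)}$ has conductor $\lambda^4$, so only $z_\lambda=i^ka/4$ contributes. For $k=0,1,2,3$, the number $(-1)^{\epsilon(a)}\psi_\lambda(i^ka/4)$ equals $1,-i,1,i$. Since $(m,i)=\pm1$, the integral equals
$$4\cdot\tfrac18\,\big(1-i\,(m,i)+1+i\,(m,i)\big)R(1)=R(1).$$
Thus $t(m)=\overline{\tilde g(m)}\,\overline{t(m)}$. Multiplying by $t(m)$ and using (6.1) completes the proof. ∎

## 7. Proof of Theorem 3

Unmarked notation is now cubic, so $(c,c)=1$ and $\sigma(c^{-1})=\sigma(c)^{-1}$. We treat two situations together:

- $d=1$, $K=F$, and $\delta\in\mathcal O^\times$;
- $d=2$, $K=F[X]/(X^2-b)$, and $\delta=1/X$, with $b$ as in Theorem 3(b) or $b=1$.

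When $b=1$ we have $K=F\times F$ and $\delta=(1,-1)$. Objects over $K$ are then tensor products of two objects over $F$. In particular $\kappa_K=\kappa^2$, and $p_K(\delta,c)=p(1,c)^2$ for $c\in F_S^\times$.

### Step 1: unfolding

Let $\theta$ be a cubic theta function over $K$ of type $(\Psi,\varphi)$. Take $\hat\varphi_f$ to be the characteristic function of a small neighbourhood of $\delta$, so that $y\in F_S^\times$ is a sixth power whenever $\hat\varphi(y\delta)\ne0$. The function
$$J(z)=\int_{F_S^\times}\hat\varphi(y\delta)\,|y|^z\,d^\times y$$
is holomorphic for $\operatorname{Re}z>0$ and positive for $z>0$.

Let $\Xi\in\mathcal M$ if $d=1$, and $\Xi\in\overline{\mathcal M}$ if $d=2$. Put $\check\Xi(c)=\overline{\Xi(1/c)}$ and
$$Y(z)=\int_{F_S^\times/\mathcal O^\times}\sum_{0\ne r\in\mathcal O}W_{r\delta}\theta(h(c)^{-1})\,\check\Xi(c)\,|c|^{2d/3-2z}\,d^\times c.$$
Write $r=r_0l^3$ with $r_0$ cubefree. If $\hat\varphi(r\delta/c^2)\ne0$, then $cr_0$ is a cube. So (3.4) and Lemma 4 give
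$$W_{r\delta}\theta(h(c)^{-1})\,\check\Xi(c)=|cr_0|^{-2d/3}\,\hat\varphi(r\delta/c^2)\,\overline{g_K(\delta,r_0)\Xi(r_0)}\,\rho_K(\delta,\Psi).$$

Unfold, so that $r$ runs modulo $\mathcal O^{\times2}$ and $c$ over $F_S^\times/\{\pm1\}$. The map $c\mapsto r/c^2$ is $2^{|S|}$-to-one and locally measure preserving. The integral over $c$ therefore gives $2^{|S|-1}|r|^{-z}J(z)$ if $r\in F_S^{\times2}$, and $0$ otherwise.

The number of $u\in\mathcal O^\times/\mathcal O^{\times2}$ with $ur\in F_S^{\times2}$ is $2^{-|S|}\sum_\chi\chi(r)$, where $\chi$ runs over the characters of $F_S^\times/\mathcal O^\times F_S^{\times2}$. Hence, for large $\operatorname{Re}z$,
$$Y(z)=\tfrac12\rho_K(\delta,\Psi)J(z)\sum_\chi L_S(3z,\chi)\sum_{0\neq r\in\mathcal O/\mathcal O^\times}\frac{\overline{g_K(\delta,r)\Xi(r)}\,\chi(r)}{|r|^{z+2d/3}}.\tag{7.1}$$

### Step 2: the case $d=1$

For $\chi\ne1$, the inner series in (7.1) comes from the Eisenstein series twisted by $\chi$. Its constant term involves $L_S(3s,\chi)/L_S(3s+1,\chi)$, so it is regular at $s=1/3$. Thus
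$$\operatorname*{Res}_{z=2/3}Y(z)=\tfrac12J(\tfrac23)\,\zeta_S(2)\,\rho(\delta,\Psi)\,\overline{\rho(\delta,\Xi)}.$$

On the other hand, the sum over $r$ in $Y(z)$ is $(\theta-\theta_N)(h(c)^{-1})$. It decreases rapidly as $|c|\to0$. As $|c|\to\infty$, automorphy under $w$ and (3.5) show that it equals $\kappa|c|^{2/3}U_c(0)+O(|c|^{-2/3})$. Here $U_c(0)=J(\frac23)(A(\delta)\Psi)(c)$. So the residue also equals
$$\tfrac12\mathfrak r\kappa J(\tfrac23)\operatorname{avg}\big(\check\Xi\cdot A(\delta)\Psi\big).$$
Since $\Xi$ is arbitrary,
$$\kappa\,(A(\delta)\Psi)(1/c)=\rho(\delta,\Psi)\,\overline{p(\delta,c)}.\tag{7.2}$$

We have $\sigma(a)\sigma(v)\sigma(a)=\sigma(a^2v)$, and every class modulo cubes contains a square. So all the operators $A(\xi)$ have the same rank. This rank is nonzero by Fourier inversion. Therefore $\rho(\delta,\cdot)\ne0$ and $p(\delta,\cdot)\neq0$.

These conclusions apply to the field $F(\sqrt b)$ in place of $F$. By taking tensor products they also apply to $F\times F$.

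### Step 3: the case $d=2$

On $F$, the Hilbert symbols of $K$ are the squares of those of $F$. So restriction of $\theta$ gives an automorphic function $\Phi$ on the cubic cover of $SL_2(\mathbb A_F)$ whose conjugate is genuine. Let $\Phi_0$ be the restriction of the constant term of $\theta$ over $K$. It is homogeneous of degree $2\cdot\frac23=1+s_0$, so Proposition 5 applies. (When $K$ is a field, this is a metaplectic version of Asai's integral.)

The $S$-integers of $K$ of trace zero form $\mathcal O\delta$. Hence $Z(s,\check\Xi)=Y(s/2+1/6)$.

Let $r\in\mathcal O$ be squarefree. Apply the Hasse–Davenport lifting and product relations at each prime dividing $r$. The quadratic Gauss sum modulo $r$ is $|r|^{1/2}\gamma(r)$, by the product formula for Weil indices. We get
$$g_K(1,r)=\Big(\frac br\Big)_6^3g(1,r)^2,\qquad|r|^{1/2}g_6(1,r)=\gamma(r)\Big(\frac2r\Big)^{-1}g(1,r)^2.$$
Since $\delta$ has norm $-1/b$, we also have $g_K(\delta,r)=(\frac br)_6^2\,g_K(1,r)$. Thus
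$$g_K(\delta,r)\,\Xi(r)=|r|^{1/2}g_6(b,r)\,\Xi^\sharp(r).$$
This holds for every $r$, since both sides vanish if $r$ is not squarefree.

So the inner series in (7.1) is $\overline{D_6(\bar s/2,b,\chi\Xi^\sharp)}$. Only $\chi=1$ can give a double pole at $s=1/3$. The left side of (4.1) is therefore
$$\tfrac23\,\mathfrak r\,J(\tfrac13)\,\rho_K(\delta,\Psi)\,\overline{\rho_6(b,\Xi^\sharp)}.$$

For the right side we use (3.5) over $K$. Fourier inversion gives
$$\int_{F_S}U_c(t)\,dt=\int_{F_S}\widehat{U_c}(y\delta)\,dy=J(\tfrac13)\,(A_K(\delta)\Psi)(c).$$
The measures match because the $S$-integers of $K$ are $\mathcal O\oplus\mathcal O\delta$. Inversion is valid because the integral of $\widehat{U_c}$ over the fibres of the trace is continuous. Indeed, at the finite places $\widehat{U_c}$ is a Schwartz function, and at each infinite place the fibre integral is a convolution of two $L^2$ functions.

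By (7.2) over $K$, the right side of (4.1) is
$$\mathfrak r\kappa\,J(\tfrac13)\,\rho_K(\delta,\Psi)\ \overline{\operatorname{avg}_{c\in F_S^\times}p_K(\delta,c)\Xi(c)}.$$
Choose $\Psi$ with $\rho_K(\delta,\Psi)\ne0$, and recall that $\nu=3\kappa$. This proves (b), and also (a) for $m=1$. The nonvanishing in (a) follows on taking $\Xi=\overline{p(1,\cdot)}^{\,2}$.

### Step 4: general $m$

Add the primes dividing $m$ to $S$. Write $\beta_a=(a,\cdot)$ for the cubic symbol of $S'$, and extend $\Xi$ to $\Xi'$ as in §3. By (3.7) and the case $m=1$,
$$\frac{\rho_6(m^2,\Xi^\sharp)}\nu=\frac{\rho_6'\big(1,(\beta_m\Xi')^\sharp\big)}{\nu'}=\frac12\operatorname{avg}_{c\in V}\ p'(1,c)^2\,\beta_m(c)\,\Xi(c_S).$$

Expand $p'(1,\cdot)$ on $V$ in the cubic characters of $\prod_{\pi\mid m}\mathcal O_\pi^\times$:
$$p'(1,c)=\sum_a\beta_a(c)^{-1}p_a(c_S),\qquad p_a\in\overline{\mathcal M}.$$
Here $a$ runs over the cubefree products of the primes dividing $m$. For $\Psi\in\mathcal M$, formula (3.7) gives
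$$\operatorname{avg}(p_a\Psi)=\rho'(1,\beta_a\Psi')/\nu'=\rho(a,\Psi)/\nu.$$
Hence $p_a=p(a,\cdot)$, which vanishes unless $a$ is squarefree.

For squarefree $a_1,a_2$, the character $\beta_m\beta_{a_1}^{-1}\beta_{a_2}^{-1}$ is trivial on $\prod\mathcal O_\pi^\times$ exactly when $m=ua_1a_2$ with $u\in\mathcal O^\times$. It then equals $(u,\cdot)$, and $(u,c)\,p(a_2,c)=p(ua_2,c)$. Taking $d_1=a_1$ and $d_2=ua_2$ gives (a). ∎
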